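# Nearly linear random generation and short straight-line programs in finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a group of order at most $2^n$, given by $k$ generators. We show that $O(k+n\log n)$ group operations suffice to produce a nearly uniform random element of $G$. We also show that every element of $G$ has a straight-line program of length $O(n\log n)$ over any generating set. The best previous bounds for general groups and generating sets were quadratic in $n$. Both problems require $\Omega(n)$ operations, so the optimal exponent in each is $1$. The algorithm is a version of Diaconis's multiplication urn in which a ball of age $a$ has weight $1/a$.

## 1. Introduction

A *group operation* is one multiplication or inversion. A *straight-line program* over $S\subseteq G$ is a sequence of elements, each of which belongs to $S$, is the inverse of an earlier term, or is the product of two earlier terms. A distribution $\mu$ on $G$ is *$\varepsilon$-uniform* if $\big||G|\mu(g)-1\big|\le\varepsilon$ for all $g\in G$.

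Two basic questions underlie computation in black-box groups. How many operations are needed to reach a prescribed element from given generators? How many are needed to produce a nearly uniform random element?

### Previous results

Let $|G|\le 2^n$, and suppose for this comparison that there are $k=O(n)$ generators.

* **Reachability.** Babai and Szemerédi [5] proved in 1984 that every element has a straight-line program of length at most $(1+\log_2|G|)^2$. Stober, Thumm and Weiß [14] recently obtained $O(n)$ for solvable groups. Their bound for general groups remains $O(n^2)$.
* **Random generation.** Babai [3] gave an algorithm using $O(n^5)$ operations and posed the problem of reducing the exponent [4]. Cooperman [7] and Dixon [8] reduced the cost to $O(n^2)$, after which further samples cost $O(n)$ each.
* **Few generators.** Marcinkowski and Mizerka [11] proved that product replacement with an accumulator mixes in $O(k^2n)$ steps. Their computer-assisted proof follows the proof of property (T) for $\operatorname{Aut}(F_k)$ in [9]. Their estimate also yields straight-line programs of length $O(k^2n)$.

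Thus the best general bound for either problem was $O(n\min\{n,k^2\})$.

### New results

The *cube distribution* of $x_1,\dots,x_t\in G$ is the law of $x_1^{b_1}\cdots x_t^{b_t}$, where the $b_i$ are independent fair bits.

**Theorem 1.** There is a randomized procedure that, given $k$ generators of any finite group $G$, produces elements $x_1,x_2,\dots$ with the following properties for every $t\ge2$.

1. Computing $x_1,\dots,x_t$ takes $O(k+t\log t)$ group operations in every run. The implied constant is absolute.
2. The cube distribution $\mu_t$ of $x_1,\dots,x_t$ satisfies
$$
\mathbb E\,\max_{g\in G}\big(|G|\mu_t(g)-1\big)^2\le 2|G|^2e^{-t/32}.
$$

The procedure makes no equality tests and uses no information about $G$.

**Corollary 2 (random generation).** Suppose we are given $k$ generators of $G$ and an integer $n\ge2$ with $|G|\le2^n$. Then $O(k+n\log n)$ group operations suffice to output a $2^{-n}$-uniform random element of $G$. With probability at least $1-2^{-n}$, the same computation yields a list of $150n$ elements whose cube distribution is $2^{-n}$-uniform. Further samples from that distribution cost $O(n)$ operations each.

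**Corollary 3 (reachability).** Let $2\le |G|\le2^n$ with $n\ge2$, and let $S$ generate $G$. Every element of $G$ has a straight-line program over $S$ of length $O(n\log n)$. This remains true if inversions are forbidden.

Both bounds are optimal in $n$ up to the factor $\log n$. Indeed, take $G=\mathbb Z/2^n\mathbb Z$ with the generator $1$. After $\ell$ operations, every computed element is represented by an integer of absolute value at most $2^\ell$. Reaching $2^{n-1}$ therefore takes at least $n-1$ operations, and an $\varepsilon$-uniform sampler with $\varepsilon<1$ must be able to reach it. So the worst-case cost of reachability, and of random generation from $O(\log|G|)$ generators, is
$$(\log|G|)^{1+o(1)}.$$

We do not decide whether the remaining factor $\log\log|G|$ can be removed. The bound of [11] is still better when $k=o(\sqrt{\log n})$, as is the reachability bound of [14] for solvable groups. Our constants are very large, and we have not tried to optimize them.

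### The method

We adapt the argument of Abrams, H. Landau, Z. Landau, Pommersheim and Zaslow [1] for Diaconis's urn. In that urn one repeatedly draws two balls labelled by group elements and adds a ball labelled by their product. They prove convergence to the uniform distribution, for a fixed group, in three steps.

1. Multiplication improves the least density of a label by a constant factor. Proper subgroups are the obstruction to getting started, and the urn escapes from them.
2. A Chernoff bound shows that the random urn inherits this improvement over a geometric window of time, with exponentially small probability of failure.
3. The improvement is iterated and the failures are summed.

In a large group the least density is zero until the urn has $|G|$ balls. We therefore track a different quantity, the number of small eigenvalues of the urn's Laplacian. Lemma 5 is the analogue of step 1 for this quantity. We also give a ball of age $a$ the weight $1/a$. Each geometric window of ages $[a,2a)$ then has constant mass, while the total mass is only logarithmic. Lemma 7 is the analogue of step 2, and it handles all these windows at once. Section 5 carries out step 3.

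A dichotomy between flattening and closeness to a subgroup also underlies [7, 8]; here we prove one for spectral projections. Lemma 7 uses a truncated form of the trace-exponential method of Ahlswede and Winter [2]. The proofs use neither property (T) nor the classification of finite simple groups.

## 2. The urn

### Notation

Assume $|G|\ge2$. Let $G$ act on $\mathbb R^G$ by left translation, and identify $\mathbb R[G]$ with the resulting algebra of matrices. The element $a=\sum_g a(g)g$ has $(h,h')$ entry $a(hh'^{-1})$. Also
$$g^{\mathsf T}=g^{-1},\qquad \operatorname{Tr}(ag^{-1})=|G|\,a(g).$$

Probability distributions on $G$ are elements of $\mathbb R[G]$, and their product is the law of a product of independent samples. The uniform distribution $u$ is the orthogonal projection onto the constant functions. Let $W$ be the orthogonal complement of the constants. Every element of $\mathbb R[G]$ preserves $W$.

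Inequalities between symmetric matrices refer to the positive semidefinite order. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm and $M_+$ for the positive part of a symmetric matrix $M$. Put
$$
\Delta_g=\tfrac14(2I-g-g^{-1}),\qquad\text{so that}\qquad 0\le\Delta_g\le I .
$$

An *urn* is a finite family of balls, each with a label in $G$ and a positive weight. Its *Laplacian* is
$$A=\sum_{\text{balls}}(\text{weight})\,\Delta_{\text{label}}.$$
Let $N_A(y)$ be the number of eigenvalues of $A$ in $(0,y]$, counted with multiplicity.

Set $\alpha=2^{-7}$. Call an urn *escaping* if, for every proper subgroup $H$, the balls with labels outside $H$ have total weight at least $\alpha$. The labels of an escaping urn generate $G$, so the kernel of its Laplacian consists exactly of the constants.

### The initial balls

The following construction is the halving step of Spielman's linear-time codes [13], carried out in a group.

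**Lemma 4.** From $k$ generators of $G$, one can construct with $O(k)$ group operations an escaping urn of total weight $\lceil\log_2k\rceil+1$.

*Proof.* For each power of two $m\ge2$, fix a bipartite multigraph $\Gamma_m$ with $m$ left vertices of degree $8$ and $m/2$ right vertices, having the following property:

> For every nonempty set $T$ of at most $\alpha m$ left vertices, some right vertex receives exactly one edge from $T$.

To see that $\Gamma_m$ exists, choose the right endpoints of all edges independently and uniformly. If a set of size $j$ violates the property, its $8j$ edges all end in some set of $4j$ right vertices. The probability of a violation is therefore at most
$$
\sum_{1\le j\le\alpha m}\binom mj\binom{m/2}{4j}\Big(\frac{8j}m\Big)^{8j}
\le\sum_{1\le j\le \alpha m}\big(e^58^4(j/m)^3\big)^j
\le\sum_{j\ge1}\Big(\frac{e^5}{512}\Big)^j<1 .
$$

Let $q=\lceil\log_2k\rceil$. Pad the generators with identity elements to form a list $X_0$ of length $2^q$. Given a list $X_i$ of length $m\ge2$, place its entries on the left vertices of $\Gamma_m$. At each right vertex, multiply the entries at the other ends of its edges, with multiplicity and in a fixed order. These $m/2$ products form $X_{i+1}$. Computing $X_1,\dots,X_q$ takes at most $16\cdot2^q=O(k)$ multiplications.

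For $0\le i\le q$, make each entry of $X_i$ a ball of weight $1/|X_i|$. The total weight is $q+1$.

Let $H$ be a proper subgroup. The list $X_0$ has an entry outside $H$. Let $i$ be the largest index for which $X_i$ has such an entry. If $i=q$, that entry has weight $1$. Suppose $i<q$ and at most an $\alpha$ fraction of the entries of $X_i$ lie outside $H$. Then some entry of $X_{i+1}$ is a product with exactly one factor outside $H$. This entry lies outside $H$, contradicting the choice of $i$. Hence the urn is escaping. ∎

The graphs $\Gamma_m$ do not depend on $G$. Explicit graphs with the same property, for other absolute constants, are provided by [6].

### The procedure

Let $\beta$ be a large absolute integer, fixed in Section 5. At time $t\ge0$, the urn consists of the balls of Lemma 4, with their original weights, and balls labelled $x_1,\dots,x_t$. The ball $x_i$ has weight $1/(t+1-i)$. This urn is escaping, and its Laplacian is
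$$
A_t=A_0+\sum_{i=1}^t\frac{\Delta_{x_i}}{t+1-i}. \tag{1}
$$
Let $w_t$ be its total weight, rounded up to an integer. Then $0\le A_t\le w_tI$.

A *draw* at time $t$ is made as follows. Select at most one ball, each ball being selected with probability equal to its weight divided by $w_t$. If no ball is selected, return the identity. If the selected ball has label $g$, return $1$, $g$ or $g^{-1}$ with probabilities $\frac12,\frac14,\frac14$. The law of a draw is $I-A_t/w_t$.

> **Rule.** The element $x_{t+1}$ is the product of $\beta w_t$ independent draws at time $t$.

For $t\ge2$, computing $x_1,\dots,x_t$ takes $O(k+t\log k+t\log t)$ operations. If $k\le t^2$, then $t\log k\le2t\log t$. Otherwise $t\log k\le\sqrt k\log k=O(k)$. This proves part 1 of Theorem 1.

Let $\mathcal F_t$ be the $\sigma$-field generated by $x_1,\dots,x_t$. Given $\mathcal F_t$, the law of $x_{t+1}$ is the symmetric matrix
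$$\nu_t=(I-A_t/w_t)^{\beta w_t}.$$
Let $P_t$ be the spectral projection of $A_t$ for the interval $(0,1/\beta]$. On $W$ we have $\nu_t\le P_t+e^{-1}(I-P_t)$. Consequently
$$
\mathbb E[\Delta_{x_{t+1}}\mid\mathcal F_t]=\tfrac12(I-\nu_t)\ \ge\ \tfrac14(I-P_t)\qquad\text{on }W. \tag{2}
$$
Our main task is to show that the expected rank of $P_t$ decays exponentially in $t$.

## 3. Small eigenvalues thin out at every scale

**Lemma 5.** Let $\eta=1/2000$. If $A$ is the Laplacian of an escaping urn and $0<y\le1$, then
$$N_A(\eta y)\le(1-\eta)N_A(y).$$

*Proof.* Suppose the inequality fails. Let $P$ and $Q$ be the spectral projections of $A$, acting on all of $\mathbb R^G$, for $[0,\eta y]$ and $[0,y]$. Their ranks are $m=N_A(\eta y)+1$ and $m'=N_A(y)+1$. Our assumption gives $m\ge2$ and $m>(1-\eta)m'$. Hence
$$m'-m\le2\eta m. \tag{3}$$

The projection $P$ is a real polynomial in $A$, so it belongs to $\mathbb R[G]$. Define $p(g)=\operatorname{Tr}(Pg)/m$. Then $p(1)=1$, $p(g^{-1})=p(g)$, and
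$$P=\frac m{|G|}\sum_gp(g)\,g .$$
We compare $P$ with
$$R=\frac m{|G|}\sum_gp(g)^2\,g .$$
Note that $\operatorname{Tr}(Rg)=mp(g)^2$. In particular $\operatorname{Tr}R=m$.

*Step 1: $0\le R\le I$.* Write $\circ$ for the entrywise product of matrices. Every diagonal entry of $P$ equals $m/|G|$. Thus
$$R=\frac{|G|}m\,P\circ P,\qquad I-R=\frac{|G|}m\,P\circ(I-P).$$
By the Schur product theorem, an entrywise product of positive semidefinite matrices is positive semidefinite. This proves the claim.

*Step 2: $R$ is close to $P$.* For every $g$,
$$
\operatorname{Tr}(R\Delta_g)=\tfrac m2\big(1-p(g)^2\big)\le m\big(1-p(g)\big)=2\operatorname{Tr}(P\Delta_g).
$$
Summing over the balls with their weights gives $\operatorname{Tr}(RA)\le2\operatorname{Tr}(PA)\le2\eta ym$. Since $A\ge y(I-Q)$ and $R\ge0$, it follows that
$$\operatorname{Tr}\big(R(I-Q)\big)\le2\eta m.$$
Since $R\le I$, inequality (3) gives $\operatorname{Tr}(R(Q-P))\le2\eta m$. Adding these bounds and using $\operatorname{Tr}P=\operatorname{Tr}R$, we obtain
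$$
\operatorname{Tr}\big(P(I-R)\big)=\operatorname{Tr}\big(R(I-P)\big)\le4\eta m. \tag{4}
$$

As $(I-R)^2\le I-R$, inequality (4) shows that both $\|P(I-R)\|_2$ and $\|(I-P)R^{1/2}\|_2$ are at most $2\sqrt{\eta m}$. Write $P-R=P(I-R)-(I-P)R$. For every $g\in G$, the Cauchy–Schwarz inequality gives
$$
\begin{aligned}
m\,|p(g)-p(g)^2|&=\big|\operatorname{Tr}\big(g(P-R)\big)\big|\\
&\le\|gP\|_2\,\|P(I-R)\|_2+\|R^{1/2}g\|_2\,\|(I-P)R^{1/2}\|_2\\
&\le4\sqrt\eta\;m .
\end{aligned}
$$
Since $4\sqrt\eta<0.09$, we conclude that
$$p(g)\notin[0.1,\,0.9]\qquad\text{for every }g\in G. \tag{5}$$

*Step 3: a proper subgroup.* Let $H=\{g:p(g)>0.9\}$, which contains the identity. We have
$$\|gP-P\|_2^2=2m\big(1-p(g)\big),\qquad \|ghP-P\|_2\le\|gP-P\|_2+\|hP-P\|_2 .$$
If $g,h\in H$, these relations give $1-p(gh)<0.4$, and then $gh\in H$ by (5). Since $G$ is finite, $H$ is a subgroup. The average of $p$ over $G$ is $\operatorname{Tr}(Pu)/m=1/m\le1/2$, so $H$ is proper.

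For $g\notin H$, statement (5) gives $p(g)<0.1$, and hence $\operatorname{Tr}(P\Delta_g)>0.45m$. Because the urn is escaping,
$$\operatorname{Tr}(PA)\ge0.45\,\alpha m>\eta m .$$
This contradicts $\operatorname{Tr}(PA)\le\eta ym$. ∎

## 4. A Chernoff bound for harmonic weights

For a symmetric $d\times d$ matrix $M$ and $0\le j\le d$, let $\sigma_j(M)$ be the sum of its $j$ largest eigenvalues. We use the majorization form of the Golden–Thompson inequality, due to Lenard [10] and Thompson [15]: for all symmetric $X,Z$ and all $j$,
$$\sigma_j(e^{X+Z})\le\sigma_j\big(e^{Z/2}e^Xe^{Z/2}\big). \tag{6}$$

**Lemma 6.** If $B$ is symmetric and $D\ge0$, then
$$\operatorname{Tr}\big[(e^{B-D}-I)_+\big]\le\operatorname{Tr}\big[(e^B-I)_+\,e^{-D}\big].$$

*Proof.* Put $Y=(e^B-I)_+$. Since $e^B\le I+Y$ and $e^{-D}\le I$,
$$e^{-D/2}e^Be^{-D/2}\le I+e^{-D/2}Ye^{-D/2}.$$
The last summand is positive semidefinite. By (6), it follows that $\sigma_j(e^{B-D})\le j+\operatorname{Tr}(Ye^{-D})$ for every $j$. Now apply the identity $\operatorname{Tr}[(M-I)_+]=\max_j(\sigma_j(M)-j)$ to $M=e^{B-D}$. ∎

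**Lemma 7.** Let $(\mathcal F_i)_{i\ge0}$ be a filtration. Let $(D_i)_{i\ge1}$ and $(P_i)_{i\ge0}$ be adapted sequences of symmetric operators on a Euclidean space of dimension $d$. Suppose that each $P_i$ is an orthogonal projection and that
$$0\le D_i\le I,\qquad \mathbb E[D_i\mid\mathcal F_{i-1}]\ge\tfrac14(I-P_{i-1}).$$
For $t\ge1$, let $K_t$ be the number of eigenvalues of $\sum_{i=1}^tD_i/(t+1-i)$ in $[0,1/32]$. Then
$$
\mathbb EK_t\le32\Big(d\,e^{-t/16}+\sum_{a=1}^te^{-a/16}\,\mathbb E\operatorname{Tr}P_{t-a}\Big).
$$

*Proof.* Fix $t$, and put $\kappa=1/16$. For $\lambda>0$ and $y\ge0$, define
$$f_\lambda(y)=\big(e^{\lambda(\kappa-y)}-1\big)_+ .$$
Then $0\le f_\lambda(y)\le e^{\kappa\lambda}$. Moreover, $f_\lambda(y)$ is nondecreasing in $\lambda$ for every $y$: it increases when $y<\kappa$ and vanishes otherwise.

Set $L_0=0$ and $\Phi_0=de^{\kappa t}$. For $1\le i\le t$, set
$$
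\lambda_i=t+1-i,\qquad L_i=L_{i-1}+\frac{D_i}{\lambda_i},\qquad
\Phi_i=\operatorname{Tr}f_{\lambda_i}(L_i),\qquad Y_i=f_{\lambda_i}(L_{i-1}).
$$
The matrix $Y_i$ is $\mathcal F_{i-1}$-measurable and satisfies
$$0\le Y_i\le e^{\kappa\lambda_i}I,\qquad\operatorname{Tr}Y_i\le\Phi_{i-1}. \tag{7}$$
For $i=1$, the trace bound follows from the definition of $\Phi_0$. For $i>1$, it follows from $\lambda_i<\lambda_{i-1}$ and the monotonicity of $f_\lambda$ in $\lambda$.

Apply Lemma 6 with $B=\lambda_i(\kappa I-L_{i-1})$ and $D=D_i$. Since $B-D=\lambda_i(\kappa I-L_i)$, we get
$$\Phi_i\le\operatorname{Tr}(Y_ie^{-D_i}).$$
The inequality $e^{-y}\le1-y/2$ on $[0,1]$ gives
$$\mathbb E[e^{-D_i}\mid\mathcal F_{i-1}]\le\tfrac78I+\tfrac18P_{i-1}.$$
Combining these two bounds with (7),
$$
\mathbb E\Phi_i\le\tfrac78\,\mathbb E\Phi_{i-1}+\tfrac18e^{\kappa\lambda_i}\,\mathbb E\operatorname{Tr}P_{i-1}.
$$

Iterate this inequality and substitute $a=t+1-i$. Since $\frac78e^\kappa\le e^{-1/16}$,
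$$
\begin{aligned}
\mathbb E\Phi_t&\le d\big(\tfrac78e^\kappa\big)^t+\tfrac17\sum_{a=1}^t\big(\tfrac78e^\kappa\big)^a\,\mathbb E\operatorname{Tr}P_{t-a}\\
&\le d\,e^{-t/16}+\sum_{a=1}^te^{-a/16}\,\mathbb E\operatorname{Tr}P_{t-a}.
\end{aligned}
$$
Finally, $\lambda_t=1$, so each eigenvalue of $L_t$ in $[0,1/32]$ contributes at least $e^{1/32}-1\ge1/32$ to $\Phi_t$. Hence $K_t\le32\Phi_t$. ∎

## 5. Proof of Theorem 1

Part 1 was proved in Section 2. For part 2, fix a positive integer $J$ with $32(1-\eta)^J\le1/100$, and set
$$\beta=32\cdot2000^J,\qquad\rho=e^{-1/32}.$$

### The rank of $P_t$ decays exponentially

Let $r_t=\mathbb E\operatorname{Tr}P_t=\mathbb E\,N_{A_t}(1/\beta)$. We claim that
$$r_t\le|G|\rho^t\qquad\text{for all }t\ge0. \tag{8}$$

The urn is escaping at every time, and $1/\beta=\eta^J/32$. Applying Lemma 5 $J$ times gives
$$N_{A_t}(1/\beta)\le(1-\eta)^JN_{A_t}(1/32).$$

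By (2), Lemma 7 applies on $W$ with $D_i=\Delta_{x_i}$ and $d=|G|-1$. Since $A_0\ge0$, equation (1) and the min–max principle give $N_{A_t}(1/32)\le K_t$. Therefore, for $t\ge1$,
$$
r_t\le\frac1{100}\Big(|G|\rho^{2t}+\sum_{a=1}^t\rho^{2a}\,r_{t-a}\Big).
$$

Clearly $r_0\le|G|$. If (8) holds at all times before $t$, then
$$
r_t\le\frac{|G|\rho^t}{100}\Big(1+\sum_{a\ge1}\rho^a\Big)\le\frac{33}{100}\,|G|\rho^t,
$$
because $\sum_{a\ge1}\rho^a=1/(e^{1/32}-1)\le32$. This proves (8).

### The cube distribution approaches the uniform distribution

Put $M_t=(I+x_t)/2$. Then $\mu_0=I$, $\mu_t=\mu_{t-1}M_t$, and $M_tM_t^{\mathsf T}=I-\Delta_{x_t}$. Write $\operatorname{Tr}_W$ for the trace on $W$, and define
$$
Z_t=\operatorname{Tr}_W(\mu_t^{\mathsf T}\mu_t)=\|\mu_t-u\|_2^2=|G|\sum_g\Big(\mu_t(g)-\frac1{|G|}\Big)^2 .
$$
By cyclicity of the trace,
$$Z_t=\operatorname{Tr}_W\big(\mu_{t-1}^{\mathsf T}\mu_{t-1}(I-\Delta_{x_t})\big).$$
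The matrix $\mu_{t-1}$ is $\mathcal F_{t-1}$-measurable. It is an average of orthogonal matrices, so $0\le\mu_{t-1}^{\mathsf T}\mu_{t-1}\le I$. Thus (2) gives
$$\mathbb EZ_t\le\tfrac34\,\mathbb EZ_{t-1}+\tfrac14r_{t-1}.$$
We have $Z_0=|G|-1$ and $7/4\le2\rho$. By (8) and induction,
$$\mathbb EZ_t\le2|G|\rho^t .$$
Since $\max_g(|G|\mu_t(g)-1)^2\le|G|Z_t$, part 2 of Theorem 1 follows. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* Take $t=150n$ in Theorem 1. The cost is $O(k+n\log n)$, and
$$\mathbb E\max_g\big(|G|\mu_t(g)-1\big)^2\le2\cdot4^ne^{-150n/32}\le8^{-n}.$$
By Markov's inequality, $\mu_t$ is $2^{-n}$-uniform with probability at least $1-2^{-n}$. Each sample from $\mu_t$ costs at most $t$ multiplications.

The unconditional law of one such sample is $\mathbb E\mu_t$. By Jensen's inequality,
$$\big||G|\,\mathbb E\mu_t(g)-1\big|\le8^{-n/2}\le2^{-n}\qquad\text{for every }g\in G,$$
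so this law is $2^{-n}$-uniform. ∎

*Proof of Corollary 3.* Choose $s_1,s_2,\dots\in S$, each outside the subgroup generated by its predecessors, until they generate $G$. Each choice at least doubles the order of that subgroup, so we obtain $k\le n$ generators.

By Corollary 2, some run of the procedure on these generators produces $x_1,\dots,x_{150n}$ with a $2^{-n}$-uniform cube distribution. That run is a straight-line program of length $O(n\log n)$. The cube distribution has full support, so every element of $G$ is a subproduct of $x_1,\dots,x_{150n}$. At most $150n$ further multiplications therefore reach any prescribed element.

To remove inversions, we use Montgomery's simultaneous inversion trick [12]. Compute all prefixes and suffixes of the word $s_1\cdots s_k$. By repeated squaring, compute the identity $s_1^{|G|}$ and
$$z=(s_1\cdots s_k)^{|G|-1}=(s_1\cdots s_k)^{-1}.$$
Then
$$s_i^{-1}=(s_{i+1}\cdots s_k)\,z\,(s_1\cdots s_{i-1}),$$
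so all the $s_i^{-1}$ are obtained with $O(n)$ multiplications in total. Now run the original program while maintaining the inverse of each value, using $(gh)^{-1}=h^{-1}g^{-1}$. This at most doubles its length and uses only multiplications. ∎
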